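\documentclass[11pt,twoside]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\F{{\mathbb F}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\dg{{\mathsf d}}
\def\Err{{\mathcal R}}
\def\Ex{{\mathcal E}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Large deviations on modular hyperbolas\\ and bilinear forms of Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center} Annotation. \end{center}

{\it\small
We bound the number of hyperbolas on which a function on $\F_p^2$ has an unusually large sum. The proof uses a version of Stepanov's method. This gives a new error term for the number of solutions to $(a+b)(c+d)=\la$ in arbitrary subsets of $\F_p$, and an asymptotic formula beyond the range of Weil's bound. For bilinear forms of Kloosterman sums of length $\sqrt p$ it gives the saving $p^{-1/12}$, up to a logarithm.}

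\section{Introduction}

Let $p$ be an odd prime, let $\la\in\F_p^*$, and let $A,B,C,D\subseteq\F_p$ be nonempty sets. We study the error term
\[
\Err:=|\{(a,b,c,d)\in A\times B\times C\times D:\ (a+b)(c+d)=\la\}|-\frac{|A||B||C||D|}{p}\,.
\]
Trivially $|\Err|\le\sqrt{|A||D|}\,|B||C|$, and Weil's bound for Kloosterman sums gives
\begin{equation}\label{f:Weil}
|\Err|\ll \sqrt{p|A||B||C||D|}\,.
\end{equation}
Bourgain \cite{B} obtained the first estimates for small sets, using growth in ${\rm SL}_2(\F_p)$. Shkredov \cite[Theorem 1]{Sh} then proved the explicit inequality
\begin{equation}\label{f:Sh}
\Err\lesssim |A|^{1/4}|B||C||D|^{1/2}+|A|^{3/4}(|B||C|)^{41/48}|D|^{1/2}\,.
\end{equation}
Stronger incidence bounds for hyperbolas followed in \cite{RW}, \cite{WW}, \cite{Zhi}. Recently Lewko \cite{L} and, independently, Miao and Xie \cite{MX} proved the Szemer\'edi--Trotter theorem in $\F_p$, and Le Quang-Ham \cite[Corollary 8.3]{Le} extended it to translates of a curve. Together with \eqref{f:Weil}, the last result yields
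\begin{equation}\label{f:ST}
|\Err|\ll(|A||B||C||D|)^{2/3}+|A||C|+|B||D|\,.
\end{equation}
To give an asymptotic formula, both \eqref{f:Weil} and \eqref{f:ST} need $|A||B||C||D|$ to be larger than $p^3$. This never happens when $|B||C|\le p$, even if $A$ and $D$ have positive density. In that situation \cite[Section 6]{Sh} saves a factor $p^{-\delta}$ with an unspecified $\delta>0$.

Our main result is the following.

\begin{theorem}\label{t:main}
For any $A,B,C,D\subseteq\F_p$ and any $\la\ne0$ one has
\[
|\Err|\ll\sqrt{|A||D|}\left((p\log p)^{1/12}(|B||C|)^{5/6}+(|B||C|)^{11/12}+|B||C|^{1/2}+|B|^{1/2}|C|\right).
\]
\end{theorem}

Up to the logarithm, the first term is smaller than the last term of \eqref{f:Sh} once $|A|\ge p^{1/3}$. For a full comparison let $|A|=|D|=N$ and $|B|=|C|=M$. Theorem \ref{t:main} gains a power of $p$ over the trivial bound and over each of \eqref{f:Weil}--\eqref{f:ST} when
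\[
p^{1/4+\eps}\le M\le p^{3/5-\eps}\qquad\mbox{and}\qquad N\ge p^{\eps}\max\{p^{1/4}M,\ M^{3/2}\}\,.
\]
If $|B|=|C|\le\sqrt p$, then the first term dominates, and we get the next statement at once.

\begin{corollary}\label{c:asymp}
Let $\eps>0$, $|B|=|C|\le\sqrt p$ and $|A||D|(|B||C|)^{1/3}\ge p^{13/6+\eps}$. Then for every $\la\neq0$ the equation $(a+b)(c+d)=\la$ has $(1+O_\eps(p^{-\eps/3}))|A||B||C||D|/p$ solutions.
\end{corollary}

For example, if $|B|=|C|=\lfloor\sqrt p\rfloor$, then it is enough that $|A||D|\gg p^{11/6+\eps}$.

Theorem \ref{t:main} comes from a statement about all hyperbolas $(x-\xi)(y-\eta)=\kappa$, $\kappa\neq0$, and an arbitrary weight on the plane.

\begin{theorem}\label{t:dev}
There is an absolute constant $C_0$ with the following property. Let $w:\F_p^2\to\C$ be a nonzero function and let $\Delta\ge C_0\|w\|_\infty$. Then the number of hyperbolas $h$ with
\[
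\Big|\sum_{P\in h}w(P)-\frac{p-1}{p^2}\sum_{P\in\F_p^2}w(P)\Big|\ge\Delta
\]
is $O\big(p+p\,\|w\|_2^4\,\Delta^{-4}\big)$.
\end{theorem}

The second moment gives only $O(p^2\|w\|_2^2\Delta^{-2})$. For the characteristic function of $S\times S$ and deviations above the mean, Zhi \cite{Zhi} obtained $O(|S|^6\Delta^{-4})$, whereas Theorem \ref{t:dev} gives $O(p|S|^4\Delta^{-4})$ for deviations of either sign. Neither the factor $p$ nor the exponent $4$ can be lowered, and the theorem fails in fields of square order, see Remark \ref{r:sharp}.

As in \cite{Sh}, bounds for hyperbolas lead to bounds for bilinear forms of the Kloosterman sums $K(n,m)=\sum_{x\in\F_p^*}e(nx+mx^{-1})$. Put
\[
S_\la(\alpha,\beta)=\sum_{n,m\in\F_p}\alpha(n)\beta(m)K(n,\la m)\,.
\]

\begin{theorem}\label{t:Kl}
Let $1\le N,M\le p$ and $\la\ne0$. Suppose that $\alpha,\beta:\F_p\to\C$ are supported on $\{1,\dots,N\}+t_1$ and $\{1,\dots,M\}+t_2$, respectively. Then
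\[
|S_\la(\alpha,\beta)-p\,\alpha(0)\beta(0)|\lesssim\|\alpha\|_2\|\beta\|_2
\left(p^{3/4}(NM)^{1/6}+p^{5/6}(NM)^{1/12}+p^{1/2}(N+M)^{1/2}\right).
\]
In particular, for $N,M\le\sqrt p$ the left--hand side is $\lesssim\|\alpha\|_2\|\beta\|_2\,p^{1-1/12}$.
\end{theorem}

At the critical length $\sqrt p$, Kowalski, Michel and Sawin \cite{KMS} saved $p^{-1/64}$, and Blomer and Pascadi \cite{BP} saved $p^{-1/32}$ by a method that works for all moduli. For $N=M$ our bound is nontrivial when $p^{2/5+\eps}\le N\le p^{3/4-\eps}$. It does not reach the length $p^{3/8+\eps}$ of \cite{KMS2}.

One may expect that, up to a factor $p^\eps$, only the last two terms in Theorem \ref{t:main} are needed. These two cannot be removed (Example \ref{e:diag}). We do not prove this stronger estimate, which would imply square--root cancellation in $S_\la(\alpha,\beta)$. We also do not improve \eqref{f:ST} for four sets of equal size.

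Let us describe the proof of Theorem \ref{t:dev}. We lift the hyperbola $(x-\xi)(y-\eta)=\kappa$ to three--dimensional space by adding the coordinate $t=(x-\xi)^{p-1}$, which equals $1$ at all its rational points. In the spirit of Stepanov \cite{St}, we construct a polynomial with a high multiplicity at {\it every} point of $\F_p^2\times\{1\}$. A constant multiplicity almost exhausts the degree of the polynomial on each lifted hyperbola. We perturb the multiplicities by a multiple of $w$, and this forces the polynomial to vanish on all hyperbolas with a large sum. These are then counted with the help of a derivation.

The use of an additional variable, and the removal of the factors preserved by a derivation before applying B\'ezout's theorem, are modelled on Lewko's argument \cite{L}. The passage from Theorem \ref{t:dev} to Theorem \ref{t:main} goes through triple products of M\"obius transformations and follows \cite[Lemma 14]{Sh}. Words of the same length were used for Kloosterman sums by Pascadi \cite{P}.

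\section{Notation}

The constants in $\ll$ and $O(\cdot)$ are absolute unless a subscript is shown, and $X\lesssim Y$ means $X\ll Y(\log p)^{O(1)}$. We write $q=p-1$, $[n]=\{1,\dots,n\}$, $e(x)=e^{2\pi ix/p}$ and $\widehat f(n)=\sum_xf(x)e(-nx)$. All norms are taken with respect to the counting measure. The number of representations of $z$ as $b_1-b_2$ with $b_1,b_2\in B$ is $r_{B-B}(z)$, and $r_{(B-B)(C-C)}(z)$ counts the quadruples with $(b_1-b_2)(c_1-c_2)=z$.

A {\it hyperbola} is a set
\[
h=\{(x,y)\in\F_p^2:\ (x-\xi)(y-\eta)=\kappa\}\,,\qquad \xi,\eta\in\F_p\,,\quad\kappa\in\F_p^*\,.
\]
We always count hyperbolas by their parameters $(\xi,\eta,\kappa)$. Such a set is the graph of a bijection from $\F_p\setminus\{\xi\}$ onto $\F_p\setminus\{\eta\}$, so $|h|=q$. For a function $w$ on $\F_p^2$ put
\[
w(h)=\sum_{P\in h}w(P)\,,\qquad\av w=p^{-2}\sum_{P\in\F_p^2}w(P)\,.
\]

\section{Preliminaries}

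The only incidence result that we use without proof is \cite[Theorem 1]{L}.

\begin{theorem}\label{t:Lewko}
Any $m$ points and $n$ lines in $\F_p^2$ have at most $3(mn)^{2/3}+m+n+mn/p$ incidences.
\end{theorem}

Consequently, given at most $m$ points and $k\ge2(1+m/p)$, the number of lines containing at least $k$ of the points is
\begin{equation}\label{f:lines}
O(m^2k^{-3}+mk^{-1})\,.
\end{equation}
We need two consequences of this. The first is known over the reals, and we use Roche-Newton's argument \cite{RN}.

\begin{lemma}\label{l:energy}
Let $B,C\subseteq\F_p$ and $Q=|B||C|$. Then
\[
\sum_{z\neq0}r^2_{(B-B)(C-C)}(z)\ll Q^3\log p+Q^4/p\,.
\]
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality the sum is at most $Q$ times the number of solutions to
\[
(b_1-b)(c_1-c)=(b_2-b)(c_2-c)\ne0\,,\qquad b,b_1,b_2\in B,\quad c,c_1,c_2\in C\,.
\]
For such a solution the points $(b,c)$, $(b_1,c_2)$, $(b_2,c_1)$ lie on a line which is neither horizontal nor vertical, and the first two of them are distinct. So the number of solutions is at most $\sum_\ell k_\ell^3$, where $\ell$ runs over such lines and $k_\ell=|\ell\cap(B\times C)|$ satisfies $2\le k_\ell\le\sqrt Q$.

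Since $\sum_\ell k_\ell^2\le2Q^2$, the lines with $k_\ell<2(1+Q/p)$ contribute $O(Q^2+Q^3/p)$. By \eqref{f:lines}, each of the remaining dyadic ranges of $k_\ell$ contributes $O(Q^2)$.
\end{proof}

The second consequence is essentially Theorem \ref{t:dev} for weights with a small support. Its first step, which turns the hyperbolas through a point into lines, is taken from \cite{WW}, \cite{Zhi}.

\begin{lemma}\label{l:small}
Let $L\ge1$ be an integer and $1\le s\le p$. Suppose that $\omega:\F_p^2\to[0,Lp]$ is supported on at most $Lp$ points and that $\|\omega\|_2^2\le Lsp^2$. Then $\omega(h)\ll_Lp$ for all but $O_L(ps^2)$ hyperbolas $h$.
\end{lemma}
\begin{proof}
Put $k_0=2L+3$. Let $\mathcal P$ be a set of $m\le Lp$ points and let $k\ge k_0$. Fix $(a,b)\in\mathcal P$. The substitution $X=(x-a)^{-1}$, $Y=(y-b)^{-1}$ sends the other points of a hyperbola through $(a,b)$ into the line $1+(a-\xi)X+(b-\eta)Y=0$. Different hyperbolas through $(a,b)$ give different lines. Apply \eqref{f:lines} with $k-1$, sum over $(a,b)$ and divide by $k$. We find that the number of hyperbolas with at least $k$ points in $\mathcal P$ is
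\begin{equation}\label{f:pin}
O(m^3k^{-4}+m^2k^{-2})\,.
\end{equation}

Put $k_*=\sqrt{p/s}$, and let $k_1$ be the first term of the sequence $k_0,2k_0,4k_0,\dots$ which is at least $k_*$. Discard the hyperbolas with at least $k_1$ points in the support of $\omega$. By \eqref{f:pin} there are $O_L(ps^2)$ of them.

For each term $k<k_1$ of the sequence put
\[
\eps_k=(k/k_*)^{1/6}<1\,,\qquad\mathcal P_k=\{P:\ \omega(P)>\eps_kp/k\}\,.
\]
Then $|\mathcal P_k|\le Lsk^2\eps_k^{-2}$. Discard also the hyperbolas with at least $k$ points in $\mathcal P_k$. By \eqref{f:pin} their number is $\ll_Ls^3k^2\eps_k^{-6}=ps^2k/k_*$, and the sum of these bounds over $k$ is $O_L(ps^2)$.

On a remaining hyperbola, list the nonzero values of $\omega$ in decreasing order. There are fewer than $k_1$ of them. The values in the positions $k,\dots,2k-1$ are at most $\eps_kp/k$ each. Hence $\omega(h)\le k_0Lp+p\sum_k\eps_k\ll_Lp$.
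\end{proof}

\section{Some results on polynomials}

For a nonzero $F\in\F_p[x,y,t]$ put
\[
\dg_1(F)=\max(i+lq)\,,\qquad\dg_2(F)=\max(j-lq)\,,\qquad\dg(F)=\dg_1(F)+\dg_2(F)\,,
\]
where the maxima are over the monomials $x^iy^jt^l$ of $F$. For $(a,b)\in\F_p^2$ let $m_F(a,b)$ be the multiplicity of $F$ at $(a,b,1)$, that is, the least total degree of a monomial in $F(a+X,b+Y,1+T)$. The quantities $\dg_1,\dg_2,\dg$ and $m_F$ are additive on products.

The restriction of $F$ to the lift of a hyperbola $h$ is the Laurent polynomial
\[
F_h(z)=F(\xi+z,\ \eta+\kappa z^{-1},\ z^q)\,.
\]
Below $F_h=0$ means that all its coefficients vanish. The next lemma bounds the average multiplicity on a hyperbola and the average multiplicity on the whole plane by the same number $\dg(F)/q$.

\begin{lemma}\label{l:degree}
Let $F\neq0$. Then

$(i)$ $m_F(h)\le\dg(F)$ for every hyperbola $h$ with $F_h\neq0$;

$(ii)$ $q\av{m_F}\le\dg(F)$.
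\end{lemma}
\begin{proof}
The exponents of $F_h$ lie between $-\dg_2(F)$ and $\dg_1(F)$, so $F_h$ has at most $\dg(F)$ nonzero roots, counted with multiplicity. At $z\in\F_p^*$ we have $z^q=1$, and $F_h$ vanishes there to order at least $m_F(\xi+z,\eta+\kappa/z)$. This proves $(i)$.

To prove $(ii)$ consider
\[
\Phi(x,y,t)=\prod_{a,b\in\F_p}F(x+a,y+b,t)\,.
\]
Translations of $x$ and $y$ do not change $\dg_1$ or $\dg_2$, so $\dg(\Phi)=p^2\dg(F)$. Since $\Phi$ is invariant under translations by $\F_p^2$, we can write $\Phi=R(x-x^p,y-y^p,t)$ with a nonzero polynomial $R(X,Y,t)$. Looking at each power of $t$ separately, we get
\[
\dg_1(\Phi)=\max(pi+lq)\,,\qquad\dg_2(\Phi)=\max(pj-lq)\,,
\]
where now the maxima are over the monomials $X^iY^jt^l$ of $R$. The polynomials $R$ and $\Phi$ have the same multiplicity at $(0,0,1)$, namely $p^2\av{m_F}$.

Take new variables $z_1,z_2$. Then $R(z_1(1-t),z_2(1-t^{-1}),t)$ is a nonzero Laurent polynomial in $t$ over $\F_p(z_1,z_2)$, and it vanishes at $t=1$ to order at least $p^2\av{m_F}$. A monomial $X^iY^jt^l$ of $R$ produces exponents between $l-j$ and $l+i$, and
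\[
q(l+i)\le pi+lq\le\dg_1(\Phi)\,,\qquad q(j-l)\le pj-lq\le\dg_2(\Phi)\,.
\]
Therefore $p^2\av{m_F}\le\dg(\Phi)/q=p^2\dg(F)/q$.
\end{proof}

All lifted hyperbolas are integral curves of the single derivation
\[
V=(x-x^p)\,\partial_x+t(y-y^p)\,\partial_y+t(t-1)\,\partial_t\,.
\]
More precisely,
\begin{equation}\label{f:V}
(VF)_h=(z-z^p)\frac{d}{dz}F_h\,.
\end{equation}
It is enough to check this for $F=x,y,t$. Since $\xi,\eta,\kappa\in\F_p$, both sides then equal $z-z^p$, $\kappa(z^{p-2}-z^{-1})$ and $z^{2q}-z^q$, respectively. Note also that
\begin{equation}\label{f:Vmon}
V(x^iy^jt^l)=\big(i(1-x^q)+jt(1-y^q)+l(t-1)\big)x^iy^jt^l\,.
\end{equation}
We call a nonzero polynomial $G$ {\it invariant} if $G$ divides $VG$. A product of invariant polynomials is invariant.

\begin{lemma}\label{l:Bezout}
Suppose that no irreducible factor of $F\ne0$ is invariant, and that $\deg_yF\le n$, $\deg_tF\le s$. Then $F_h=0$ for at most $(2s+1)n+sq$ hyperbolas $h$.
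\end{lemma}
\begin{proof}
If $F_h=0$, then $G_h=0$ for an irreducible factor $G$ of $F$, and $(VG)_h=0$ by \eqref{f:V}. Clearly $G\notin\F_p[x]$. By Gauss's lemma, $G$ and $VG$ are coprime as polynomials in $y,t$ over the field $\F_p(x)$. Each $h$ with $G_h=0$ gives a common zero
\[
(y,t)=\big(\eta+\kappa(x-\xi)^{-1},\ (x-\xi)^q\big)
\]
of these two polynomials, and different hyperbolas give different zeros.

Let $(n_G,s_G)$ be the bidegree of $G$ in $(y,t)$. By \eqref{f:Vmon}, the bidegree of $VG$ is at most $(n_G+q,s_G+1)$. B\'ezout's theorem in $\mathbb P^1\times\mathbb P^1$ bounds the number of common zeros by $n_G(s_G+1)+s_G(n_G+q)$. It remains to sum over $G$, using $\sum n_G\le n$ and $\sum s_G\le s$.
\end{proof}

An invariant polynomial can vanish on many more hyperbolas, but its multiplicities have a very special form.

\begin{lemma}\label{l:invariant}
If $G$ is invariant, then for all $a,a',b,b'\in\F_p$ one has
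\[
m_G(a,b)+m_G(a',b')\equiv m_G(a,b')+m_G(a',b)\pmod p\,.
\]
\end{lemma}
\begin{proof}
Write $VG=\Lambda G$. By \eqref{f:Vmon}, the derivation $V$ increases $\dg_1$ by at most $q$ and does not increase $\dg_2$. So every monomial $x^iy^jt^l$ of $\Lambda$ satisfies $i+lq\le q$ and $j\le lq$. This means that $\Lambda=\Lambda_0(x)+t\Lambda_1(y)$.

In the coordinates $X=x-a$, $Y=y-b$, $T=t-1$ we have
\[
V=(X-X^p)\,\partial_X+(1+T)(Y-Y^p)\,\partial_Y+(T+T^2)\,\partial_T\,.
\]
This is the Euler operator $X\partial_X+Y\partial_Y+T\partial_T$ plus terms which raise the total degree. Comparing the homogeneous parts of degree $m_G(a,b)$ in $VG=\Lambda G$, we obtain $m_G(a,b)=\Lambda_0(a)+\Lambda_1(b)$ in $\F_p$. The congruence follows.
\end{proof}

\section{Large deviations on hyperbolas}

We begin with a version of Theorem \ref{t:dev} for integer weights.

\begin{proposition}\label{p:int}
There is an absolute constant $C_1>0$ such that the following holds. Let $s$ be an integer with $1\le s\le p/8$, and let $\sigma:\F_p^2\to\Z$ satisfy
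\[
\|\sigma\|_\infty\le p/8\,,\qquad-1\le\av\sigma\le0\,,\qquad\av{\sigma^2}\le s\,.
\]
Then $\sigma(h)<C_1p$ for all but $O(ps^2)$ hyperbolas $h$.
\end{proposition}
\begin{proof}
{\it Step 1: the auxiliary polynomial.} Consider the span of the monomials $x^iy^jt^l$ with
\[
0\le l\le s\,,\qquad0\le i\le(s-l)q+2p\,,\qquad0\le j\le lq+2p\,.
\]
Its dimension is greater than
\begin{equation}\label{f:dim}
\sum_{l=0}^s\big(l(s-l)q^2+2psq\big)=\frac{s(s+1)}6\big((s-1)q^2+12pq\big)\,.
\end{equation}
We look for $F$ in this space with $m_F\ge s+\sigma$ at every point of $\F_p^2$.

At a point $P$, expand $F$ in powers of $t-1$. For $0\le k\le s$ the coefficient of $(t-1)^{s-k}$ is a polynomial in $x,y$, and it must have multiplicity at least $\sigma(P)+k$ at $P$. This imposes at most $(\sigma(P)+k)(\sigma(P)+k+1)/2$ homogeneous linear conditions. The bound is also valid when $\sigma(P)+k\le0$, because a product of two consecutive integers is nonnegative. So the total number of conditions is at most
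\begin{equation}\label{f:cond}
p^2\left(\frac{s+1}2\av{\sigma^2}+\frac{(s+1)^2}2\av\sigma+\frac{s(s+1)(s+2)}6\right)\le\frac{s(s+1)}6\,(s+5)p^2\,.
\end{equation}
We have
\[
(s+5)p^2-(s-1)q^2=(s-1)(2p-1)+6p^2\le8p^2\le12pq\,,
\]
so \eqref{f:cond} does not exceed \eqref{f:dim}. Hence there is $F\ne0$ with
\[
m_F\ge s+\sigma\,,\qquad\dg(F)\le sq+4p\,,\qquad\deg_yF\le sq+2p\,,\qquad\deg_tF\le s\,.
\]

{\it Step 2: the factors which are not invariant.} Write $F=F_1F_2$, where $F_1$ is the product of the invariant irreducible factors of $F$, taken with their multiplicities. Put $m_1=m_{F_1}$ and $m_2=m_{F_2}$. By Lemma \ref{l:Bezout}, we have $(F_2)_h\neq0$ for all but $O(ps^2)$ hyperbolas. For such $h$ the two parts of Lemma \ref{l:degree} give
\begin{equation}\label{f:m2}
m_2(h)\le\dg(F)-\dg(F_1)\le sq+4p-q\av{m_1}\,.
\end{equation}

{\it Step 3: the invariant factors.} We show that, outside $O(p)$ points, $m_1$ coincides with a function whose sums over all hyperbolas are nearly equal.

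By Lemma \ref{l:degree} we have $\av{m_F}\le s+4p/q\le s+6$. In particular $\av{m_1}\le7s$, and the nonnegative function $m_F-s-\sigma$ has mean at most $7$. On the set
\[
\Ex=\{P\in\F_p^2:\ m_1(P)\ge p/2\}
\]
this function is at least $p/4$. Therefore $|\Ex|\le28p$.

Given $(a_0,b_0)\in\F_p^2$, let $\Ex'$ be the set of all $(a,b)$ such that $\{a,a_0\}\times\{b,b_0\}$ meets $\Ex$. The mean of $|\Ex'|$ over $(a_0,b_0)$ is at most $4|\Ex|$. By Markov's inequality we can fix $(a_0,b_0)$ with
\[
|\Ex'|\le336p\qquad\mbox{and}\qquad m_1(a_0,b_0)\le21s\,.
\]
Put $\nu=\min\{m_1,p\}$ and
\[
m_*(a,b)=\nu(a,b_0)+\nu(a_0,b)-\nu(a_0,b_0)\,,
\]
so that $-21s\le m_*\le2p$. If $(a,b)\notin\Ex'$, then both sides of the congruence of Lemma \ref{l:invariant}, with $G=F_1$ and $(a',b')=(a_0,b_0)$, lie in $[0,p)$. Hence they are equal. Thus $m_1=m_*$ outside $\Ex'$, and
\[
\av{m_*}\le\av{m_1}+2|\Ex'|/p=\av{m_1}+O(1)\,.
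\]
The function $m_*$ is the sum of a function of $a$ and a function of $b$. On a hyperbola the first coordinate takes each value except $\xi$ once, and the second takes each value except $\eta$ once. So for every $h$
\begin{equation}\label{f:m*}
m_*(h)=p\av{m_*}-m_*(\xi,\eta)\le q\av{m_1}+O(p)\,.
\end{equation}

{\it Step 4: conclusion.} Let $\omega=22s+|\sigma|$ on $\Ex'$ and $\omega=0$ elsewhere. Then everywhere on $\F_p^2$
\[
s+\sigma\le m_2+m_*+\omega\,.
\]
Indeed, outside $\Ex'$ the right--hand side equals $m_F$, and on $\Ex'$ it is at least $s+|\sigma|$. Sum this inequality over a hyperbola with $(F_2)_h\ne0$ and use \eqref{f:m2} and \eqref{f:m*}. The terms $sq$ and $q\av{m_1}$ cancel, and we obtain
\[
\sigma(h)\le\omega(h)+O(p)\,.
\]
Finally, $\omega$ is supported on $O(p)$ points, $\omega\le3p$, and $\|\omega\|_2^2\ll ps^2+sp^2\ll sp^2$. By Lemma \ref{l:small}, we have $\omega(h)\ll p$ for all but $O(ps^2)$ hyperbolas.
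\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dev}]
We may assume that $p\ge16$. Put
\[
C_0=64(C_1+1)\,,\qquad\tau=2(C_1+1)p/\Delta\,,\qquad s=\big\lceil2+2\tau^2p^{-2}\|w\|_2^2\big\rceil\,.
\]
Since $s\ll1+\|w\|_2^2\Delta^{-2}$, it suffices to prove the bound $O(ps^2)$. There are fewer than $p^3$ hyperbolas, so we may assume that $s\le p/8$.

If $|w(h)-q\av w|\ge\Delta$, then $w'(h)\ge\Delta/2$ for one of the four functions $w'=\pm{\rm Re}\,(w-\av w)$, $\pm{\rm Im}\,(w-\av w)$. Each of them satisfies $\av{w'}=0$, $\|w'\|_2\le\|w\|_2$ and $\|w'\|_\infty\le2\Delta/C_0$. Let $\sigma=\lfloor\tau w'\rfloor$. Then
\[
\|\sigma\|_\infty\le p/16+1\le p/8\,,\qquad -1\le\av\sigma\le0\,,\qquad\av{\sigma^2}\le s\,.
\]
Moreover, $w'(h)\ge\Delta/2$ implies $\sigma(h)\ge\tau\Delta/2-q\ge C_1p$. It remains to apply Proposition \ref{p:int}.
\end{proof}

\begin{remark}\label{r:sharp}
Let $p$ be large and let $\chi$ be the Legendre symbol. For $w(x,y)=\chi(xy)$ we have $|w(h)|=q=\|w\|_2$ on all $q$ hyperbolas $xy=\kappa$. So the factor $p$ in Theorem \ref{t:dev} is needed.

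For $w(x,y)=e(x+y)$ we have $\|w\|_2=p$ and $|w(h)|=|K(1,\kappa)|$. The identity $\sum_{\kappa\ne0}|K(1,\kappa)|^2=p^2-p-1$ and Weil's bound show that $|w(h)|\ge\sqrt p/2$ for $\gg p^3$ hyperbolas. So the exponent $4$ cannot be lowered.

Finally, in a field of order $r^2$ let $w$ be the characteristic function of $\F_r\times\F_r$. Then about $r^3$ hyperbolas have a deviation of about $\|w\|_2=r$, while the analogue of Theorem \ref{t:dev} would allow only $O(r^2)$.
\end{remark}

\section{Incidences for hyperbolas}

Theorem \ref{t:main} is the case of characteristic functions in the next result.

\begin{theorem}\label{t:weights}
Let $B,C\subseteq\F_p$ be nonempty sets, $Q=|B||C|$ and $\la\ne0$. Let $f_1,f_2,\theta_1,\theta_2:\F_p\to\C$, where $\theta_1,\theta_2$ are supported on $B,C$, respectively, and are bounded by $1$ in absolute value. Then
\[
\left|\sum_{(a+b)(c+d)=\la}f_1(a)\theta_1(b)\theta_2(c)f_2(d)-\frac{\widehat f_1(0)\widehat\theta_1(0)\widehat\theta_2(0)\widehat f_2(0)}p\right|\ll\|f_1\|_2\|f_2\|_2\,Q\,\delta\,,
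\]
where
\[
\delta=(p\log p)^{1/12}Q^{-1/6}+Q^{-1/12}+|B|^{-1/2}+|C|^{-1/2}\,.
\]
\end{theorem}
\begin{proof}
Let $\iota$ be the involution of $\F_p$ given by $\iota(x)=\la/x$ for $x\ne0$ and $\iota(0)=0$. Define operators on $\ell^2(\F_p)$ by $Jf=f\circ\iota$,
\[
P_1f(x)=\frac1{|B|}\sum_b\theta_1(b)f(x+b)\,,\qquad P_2f(x)=\frac1{|C|}\sum_c\theta_2(c)f(x-c)\,,
\]
and put $T=P_1JP_2$. These operators and their adjoints have norm at most $1$. They preserve the space of constant functions and the space $\ell_0^2$ of functions with zero sum.

The sum in the theorem differs from $Q\sum_af_1(a)(Tf_2)(a)$ only by the terms with $a+b=c+d=0$. These contribute at most $\sqrt Q\|f_1\|_2\|f_2\|_2$, which is acceptable. The constant component of $f_2$ gives exactly the main term. So it is enough to prove that $\rho\ll\delta$, where $\rho\le1$ is the norm of $T$ on $\ell^2_0$. We may assume that
\begin{equation}\label{f:rho}
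\rho^2\ge6/\min\{|B|,|C|\}\,.
\end{equation}

Choose unit vectors $u,v\in\ell_0^2$ with $Tv=\rho u$ and $T^*u=\rho v$. Since $\rho u=P_1(JP_2v)$ and $\rho v=P_2^*(JP_1^*u)$, the Cauchy--Schwarz inequality gives $\|u\|_\infty\le\rho^{-1}|B|^{-1/2}$ and $\|v\|_\infty\le\rho^{-1}|C|^{-1/2}$. Thus the function $w(x,y)=\overline{u(x)}v(y)$ satisfies
\begin{equation}\label{f:w}
\av w=0\,,\qquad\|w\|_2=1\,,\qquad\|w\|_\infty\le\rho^{-2}Q^{-1/2}\,.
\end{equation}
Also, the sum of $w$ over the graph of any injective map is at most $1$ in absolute value.

We now expand $\rho^3=\langle TT^*Tv,u\rangle$ and remove the zero differences. Write $P_1^*P_1=\gamma_1I+R_1$ and $P_2P_2^*=\gamma_2I+R_2$, where $0\le\gamma_1\le1/|B|$ and $0\le\gamma_2\le1/|C|$. Here $R_1$ is a linear combination of the shifts by $b_*\neq0$ with coefficients of modulus at most $r_{B-B}(b_*)/|B|^2$, and $R_2$ has the same form with $C$ in place of $B$. Since $J^*=J=J^{-1}$, we have
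\[
W:=P_1JR_2JR_1JP_2=TT^*T-\gamma_2P_1P_1^*T-\gamma_1TP_2^*P_2+\gamma_1\gamma_2T\,.
\]
By \eqref{f:rho} it follows that
\[
|\langle Wv,u\rangle|\ge\rho^3-3\rho/\min\{|B|,|C|\}\ge\rho^3/2\,.
\]
Hence
\begin{equation}\label{f:expand}
\frac{\rho^3}2\le Q^{-3}\sum\Big|\sum_{x\in\F_p}w(x,\pi(x))\Big|\,,\qquad\pi(x)=\iota\big(\iota(\iota(x+b)+c_*)+b_*\big)-c\,,
\end{equation}
where the outer sum is over all $(b,b_1,b_2,c,c_1,c_2)\in B^3\times C^3$ with $b_*=b_1-b_2\neq0$ and $c_*=c_1-c_2\ne0$.

Put $n=\la+b_*c_*$. The equation $n=0$ determines any one of $b_1,c_1$ from the other five variables. So the tuples with $n=0$ contribute at most $1/\max\{|B|,|C|\}\le Q^{-1/2}$ to \eqref{f:expand}.

Let $n\ne0$. There are at most three $x$ for which one of the arguments of $\iota$ in \eqref{f:expand} vanishes. For all other $x$ we have
\[
\pi(x)+c=\frac{\la(\la+c_*(x+b))}{n(x+b)+\la b_*}\,,
\]
so the point $(x,\pi(x))$ lies on the hyperbola
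\begin{equation}\label{f:hyp}
\Big(x+b+\frac{\la b_*}n\Big)\Big(y+c-\frac{\la c_*}n\Big)=\frac{\la^3}{n^2}\,.
\end{equation}
Thus the graph of $\pi$ and this hyperbola differ in at most five points. Let $Q^3\mu(h)$ be the number of tuples with $b_*c_*n\ne0$ for which \eqref{f:hyp} is the hyperbola $h$. Then $\sum_h\mu(h)\le1$, and \eqref{f:w}, \eqref{f:expand} give
\begin{equation}\label{f:rho3}
\rho^3\ll\sum_h\mu(h)|w(h)|+\rho^{-2}Q^{-1/2}\,.
\end{equation}

Next we estimate $\|\mu\|_2$. Write $\mu=\mu'+\mu''$, where $\mu'$ counts the tuples with $n\in[q/2]$. Suppose that two tuples from the same class give the same hyperbola. Then they have the same $n^2$, hence the same $n$, and hence the same nonzero product $b_*c_*$. Moreover, $b$ and $c$ are determined by the hyperbola together with $b_*$ and $c_*$. By Lemma \ref{l:energy},
\begin{equation}\label{f:mu}
\|\mu\|_2^2\le2\|\mu'\|_2^2+2\|\mu''\|_2^2\le2Q^{-5}\sum_{z\ne0}r^2_{(B-B)(C-C)}(z)\ll\frac{\log p}{Q^2}+\frac1{pQ}\,.
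\end{equation}

Recall that $|w(h)|\le1$ for all $h$. By Theorem \ref{t:dev}, for every $\Delta\ge C_0\|w\|_\infty$ there are $O(p\Delta^{-4})$ hyperbolas with $|w(h)|\ge\Delta$. By the Cauchy--Schwarz inequality their $\mu$--measure is $O(\sqrt p\,\|\mu\|_2\Delta^{-2})$. Taking $\Delta_1=C_0\|w\|_\infty+(p\|\mu\|_2^2)^{1/4}$, we obtain
\[
\sum_h\mu(h)|w(h)|\ll\Delta_1+\sqrt p\,\|\mu\|_2\int_{\Delta_1}^\infty\frac{d\Delta}{\Delta^2}\ll\Delta_1\,.
\]
Substitute this into \eqref{f:rho3} and use \eqref{f:w} and \eqref{f:mu}. We get
\[
\rho^3\ll\Big(\frac{p\log p}{Q^2}+\frac1Q\Big)^{1/4}+\rho^{-2}Q^{-1/2}\,.
\]
If the last term dominates, then $\rho\ll Q^{-1/10}\le Q^{-1/12}$. In either case $\rho\ll\delta$.
\end{proof}

\begin{example}\label{e:diag}
Let $A=B=[n]$, let $C$ be any nonempty set with $n|C|\le p/4$, and put $D=\la/(A+B)-C$. The equation has $n^2|C|$ solutions. Since $|D|\le2n|C|$, the main term is at most half of this number. Thus $\Err\gg\sqrt{|A||D|}\,|B||C|^{1/2}$. By symmetry, neither of the last two terms in Theorem \ref{t:main} can be removed.
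\end{example}

\section{On bilinear forms of Kloosterman sums}

A trigonometric polynomial with frequencies in an interval of length $N$ can be written as a convolution with a modulated interval of length about $p/N$. This reduces Theorem \ref{t:Kl} to Theorem \ref{t:weights}.

\begin{proof}[Proof of Theorem \ref{t:Kl}]
Put $\varphi_1(x)=\sum_n\alpha(n)e(nx)$ and $\varphi_2(y)=\sum_m\beta(m)e(my)$. Then
\[
S_\la(\alpha,\beta)=\sum_{xy=\la}\varphi_1(x)\varphi_2(y)\,.
\]
Let $B=\{0,1,\dots,\lfloor p/(6N)\rfloor\}$, so that $|B|\ge p/(6N)$. Put $\theta_1(b)=e(t_1b)$ for $b\in B$ and $\theta_1(b)=0$ otherwise. For $j\in[N]$ we have
\[
{\rm Re}\,\widehat\theta_1(t_1+j)=\sum_{b\in B}\cos(2\pi jb/p)\ge|B|/2\,.
\]
So we can define
\[
f_1(x)=\sum_{n\in[N]+t_1}\frac{\alpha(n)}{\widehat\theta_1(n)}\,e(nx)\,.
\]
Then $\varphi_1(x)=\sum_{a+b=x}f_1(a)\theta_1(b)$ and $\widehat f_1(0)\widehat\theta_1(0)=p\,\alpha(0)$. By the Parseval identity, $\|f_1\|_2\le2\sqrt p\,\|\alpha\|_2/|B|$. Define $C,\theta_2,f_2$ in the same way from $M,t_2,\beta$. Theorem \ref{t:weights} gives
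\[
|S_\la(\alpha,\beta)-p\,\alpha(0)\beta(0)|\ll p\,\|\alpha\|_2\|\beta\|_2\,\delta\,.
\]
Since $|B|\gg p/N$ and $|C|\gg p/M$, we have
\[
\delta\ll(\log p)^{1/12}\,\frac{(NM)^{1/6}}{p^{1/4}}+\frac{(NM)^{1/12}}{p^{1/6}}+\Big(\frac{N+M}p\Big)^{1/2},
\]
and the theorem follows.
\end{proof}

\end{document}
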